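\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{problem}[thm]{Problem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\BC}{\mathbb C}
\newcommand{\BD}{\mathbb D}
\newcommand{\BF}{\mathbb F}
\newcommand{\BP}{\mathbb P}
\newcommand{\BQ}{\mathbb Q}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\CE}{\mathcal E}
\newcommand{\CH}{\mathcal H}
\newcommand{\CK}{\mathcal K}
\newcommand{\CN}{\mathcal N}
\newcommand{\CO}{\mathcal O}
\newcommand{\CT}{\mathcal T}
\newcommand{\CV}{\mathcal V}
\newcommand{\CW}{\mathcal W}
\newcommand{\FM}{\mathfrak M}
\newcommand{\FP}{\mathfrak P}
\newcommand{\sB}{\mathsf B}
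\newcommand{\sZ}{\mathsf Z}
\newcommand{\ba}{{\boldsymbol\alpha}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\inv}{\mathrm{wt}_0}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\td}{\mathrm{td}}
\newcommand{\RHom}{R\mathcal{H}om}
\DeclareMathOperator*{\Res}{Res}

\begin{document}

\title[A residue formula for one-dimensional sheaves]{A residue formula for the cohomology rings of moduli of one-dimensional sheaves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a closed formula for every tautological intersection number on the moduli space $M_{d,\chi}$ of one-dimensional sheaves on the projective plane, for all coprime $d$ and $\chi$. It is the counterpart of the formula of Witten and Jeffrey--Kirwan for bundles on a curve, and it determines the cohomology ring of $M_{d,\chi}$ for every $d$. The formula holds for virtual classes on every smooth projective surface, and it has a Verlinde form. A companion sum over roots of unity determines the cohomology ring of the stack $\mathfrak M_{d,\chi}$ with no coprimality assumption.
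\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

\subsection{Overview and main results}
Let $S$ be a smooth complex projective surface with an ample class $H$. A \emph{topological type} is a pair $\alpha=(\beta,\chi)$, where $\beta\in H^2(S,\BZ)$ is a nonzero effective class and $\chi\in\BZ$. Its degree and slope are
\[
d=\beta\cdot H,\qquad \mu=\chi/d.
\]
Let $\FM_\alpha$ be the stack of semistable one-dimensional sheaves $F$ with $c_1(F)=\beta$ and $\chi(F)=\chi$. If $\gcd(d,\chi)=1$, the moduli space $M_\alpha$ is projective and has a virtual class of dimension $\beta^2+1$. On a del Pezzo surface, $M_\alpha$ is smooth and this is its fundamental class. For the plane we write $\FM_{d,\chi}$ and $M_{d,\chi}$.

Kononov, Lim, Moreira and Pi \cite{KLMP} posed the problem of finding the rings $H^*(\FM_{d,\chi})$ and $H^*(M_{d,\chi})$. They solved it for the stacks with $d\le4$ and for the coprime spaces with $d=5$. Their approach is to construct relations among tautological classes. On $M_{5,1}$ it misses three relations, which they recover by Poincar\'e duality. By the same duality, all the rings $H^*(M_{d,\chi})$ are determined by a solution to the following problem.

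\begin{problem}\label{prob}
Compute $\int_{M_{d,\chi}}\tau$ for every tautological class $\tau$ and all coprime $d,\chi$.
\end{problem}

For bundles on a curve, the analogous problem was solved by the formula of Witten \cite{Wit} and Jeffrey--Kirwan \cite{JK}. We give a formula of the same kind. It has two ingredients.

\subsubsection*{Integrals over Hilbert schemes}
Let $P_\alpha$ be the space of stable pairs $s\colon\CO_S\to F$, where $F$ is pure of type $\alpha$ and $s$ has finite cokernel. It is the Hilbert scheme of $\chi+\frac12\beta(\beta+K_S)$ points on the universal curve of class $\beta$ \cite[Proposition B.8]{PT}, and it does not depend on $H$.

We write $\ba\vdash_k\alpha$ for an ordered decomposition $\alpha=\alpha_1+\dots+\alpha_k$ into topological types $\alpha_i=(\beta_i,\chi_i)$, of degrees $d_i$, such that
\[
P_\ba=P_{\alpha_1}\times\dots\times P_{\alpha_k}
\]
is nonempty. There are finitely many such decompositions. Let $\BF_i$ be the universal sheaves, and let $p$ denote the projection along $S$. We write $e^{z_i}$ for a trivial line bundle of equivariant weight $z_i$, and put
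\[
\CH_i=Rp_*\BF_i,\qquad \CN(z)=-\sum_{i\ne l}\RHom_p(\BF_l,\BF_i)\,e^{z_i-z_l}.
\]
A \emph{descendent} $\tau$ is a formal polynomial in the K\"unneth components of the Chern character of a universal sheaf. It has \emph{weight zero} if it is unchanged when that sheaf is twisted by a line bundle from the parameter space; see Section \ref{sec: desc}. Let $\tau(z)$ be its value on $\bigoplus_i\BF_i\,e^{z_i}$, and define
\begin{equation}\label{eq: Z}
\sZ_\ba(\tau;z)=\int_{[P_\ba]^\vir}\frac{\tau(z)\,\prod_i\td(\CH_i)}{e(\CN(z))}.
\end{equation}
This is a rational function with poles on the hyperplanes $z_i=z_l$. For $\BP^2$ it is a finite sum over tuples of partitions (Section \ref{sec: toric}).

\subsubsection*{A residue operator}
Let $\CT_k$ be the set of the $(k-1)!$ maps $\pi\colon\{1,\dots,k-1\}\to\{2,\dots,k\}$ with $\pi(i)>i$. Each is a tree with root $k$, in which $\pi(i)$ is the parent of $i$. Let $I(i)$ be the set of vertices whose path to the root contains $i$. We set $z_k=0$ and use the coordinates $y_i=z_i-z_{\pi(i)}$.

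For $c\in\BQ^k$ write $c_I=\sum_{i\in I}c_i$, and let $\{\cdot\}$ denote the fractional part. For a meromorphic germ $f(z)$ with poles on the hyperplanes $z_i=z_l$, define
\begin{equation}\label{eq: B}
\sB_c(f)=\sum_{\pi\in\CT_k}\ \Res_{y_{k-1}=0}\cdots\Res_{y_1=0}\ f\cdot\prod_{i=1}^{k-1}\frac{e^{\{c_{I(i)}\}y_i}\,dy_i}{1-e^{y_i}}.
\end{equation}
For $k=1$ this means $\sB_c(f)=f(0)$. For $k=2$ and $m\ge0$,
\[
\sB_c\big((z_1-z_2)^{-m}\big)=-B_m(\{c_1\})/m!,
\]
where $B_m$ is the Bernoulli polynomial. In general, $\sB_c$ gives the multiple Bernoulli polynomials of Szenes \cite{Sze}.

Twisting by $\CO(H)$ adds $d$ to $\chi$, so there is no loss in assuming $\chi>0$. Here is the main result.

\begin{thm}\label{thm: main}
Let $S$ be a smooth projective surface. Suppose that $\gcd(d,\chi)=1$ and $\chi>0$. Then for every descendent $\tau$ of weight zero,
\begin{equation}\label{eq: main}
\int_{[M_\alpha]^\vir}\tau=\sum_{k\ge1}\frac1{k!}\sum_{\ba\vdash_k\alpha}
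\sB_c\Big(e^{\sum_i(\chi_i-c_i)z_i}\,\sZ_\ba(\tau;z)\Big),\qquad c_i=\frac{\chi\,d_i}{d}.
\end{equation}
\end{thm}

On the plane, the algebra $\BD_{\alpha,\inv}$ of weight zero descendents surjects onto $H^*(M_{d,\chi})$ \cite[Theorem 1.3]{KLMP}. Poincar\'e duality therefore gives the following.

\begin{cor}\label{cor: ring}
Let $S=\BP^2$, and let $\mathsf I(\tau)$ denote the right hand side of \eqref{eq: main}. For all coprime positive $d$ and $\chi$,
\[
H^*(M_{d,\chi},\BQ)\simeq\BD_{\alpha,\inv}\big/\big\{\tau\ \big|\ \mathsf I(\tau\tau')=0\text{ for all }\tau'\in\BD_{\alpha,\inv}\big\}.
\]
\end{cor}

The theorem also has a Verlinde form. Let $\CE$ be a $K$-theory class built from complexes $Rp_*(\BF\otimes A)$, with $A\in K(S)$, by sums, tensor products, duals, exterior powers and determinants. Suppose that $\CE$ has weight zero. This includes the determinant line bundles on $M_\alpha$. We write $\chi^\vir$ for the Euler characteristic twisted by the virtual structure sheaf, and $\chi_I=\sum_{i\in I}\chi_i$.

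\begin{cor}\label{cor: verlinde}
Under the assumptions of Theorem \ref{thm: main}, the number $\chi^\vir(M_\alpha,\CE)$ equals
\[
\sum_{k\ge1}\frac1{k!}\sum_{\ba\vdash_k\alpha}\ \sum_{\pi\in\CT_k}\ \Res_{y_{k-1}=0}\cdots\Res_{y_1=0}\
\chi^\vir\Big(P_\ba,\frac{\CE(z)}{\Lambda_{-1}\CN(z)^\vee}\Big)
\prod_{i=1}^{k-1}\frac{e^{(\chi_{I(i)}-\lfloor c_{I(i)}\rfloor)y_i}\,dy_i}{1-e^{y_i}}.
\]
\end{cor}

We obtain \eqref{eq: main} as a limit of finite sums $\langle\tau\rangle_{N,L}$ over $N$-th roots of unity, defined in \eqref{eq: VI}. These sums make sense for every $\alpha$, and they determine the rings of the stacks.

\begin{thm}[Theorem \ref{thm: stack}]\label{thm: stack intro}
Let $S=\BP^2$, let $\alpha$ be any topological type, twisted so that $\chi$ is large, and fix $n\ge0$. For suitable large $N$ and $L$, a descendent $\tau$ of degree at most $n$ vanishes in $H^*(\FM_\alpha)$ if and only if $\langle\tau\tau'\rangle_{N,L}=0$ for every descendent $\tau'$.
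\end{thm}

\begin{rmk}
On the plane, \eqref{eq: main} involves at most $d-1$ residues, and fewer when $\chi$ is small. For $M_{5,1}$ it consists of one integral over $P_{5,1}$ and four single residues; see Example \ref{ex: M51}.
\end{rmk}

\subsection{Framed pairs}
The proof uses the space $P^N_\alpha$ of pure sheaves with $N$ sections that generate the sheaf at its generic points. This space contains unstable sheaves. We remove them by imposing $L\approx\mu N$ general linear conditions, each supported on a curve in $|H|$. On a quotient of degree $d'$ these are about $N\mu d'$ equations. A destabilizing quotient has too few sections to satisfy them. Hence the solutions form a subscheme of a projective bundle over $M_\alpha$, and we can compare integrals on $P^N_\alpha$ and on $M_\alpha$ with no wall-crossing terms.

A torus acts on $P^N_\alpha$, and its fixed loci are the products $P_\ba$. We specialize its weights to $N$-th roots of unity, evaluate the resulting sum by residues, and let $N\to\infty$.

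\subsection{Earlier work}
The closest earlier work is that of Marian and Oprea \cite{MO1,MO2}, which builds on Bertram--Daskalopoulos--Wentworth \cite{BDW}. They transfer intersection numbers on the moduli of bundles on a curve to a Quot scheme, localize with roots of unity as weights, and recover the Jeffrey--Kirwan formula for large $N$. Our strategy is theirs. They use the irreducibility of Quot schemes of large degree, whereas our pair spaces are in general obstructed. The comparison in Section \ref{sec: cut} is what allows us to work with virtual classes.

For torsion-free sheaves on a surface, Mochizuki \cite{Moc} expresses descendent integrals through Hilbert schemes of points and Seiberg--Witten invariants. Theorem \ref{thm: main} plays this role in rank zero. One-dimensional sheaves can also be studied by wall-crossing from pairs \cite{Joy,BLM}, or, on the plane, through quiver presentations \cite{LM}. These methods give algorithms for the integrals. To our knowledge, a closed formula such as \eqref{eq: main} has not appeared before.

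The $P=C$ conjecture and the GV/PT correspondence, which motivated \cite{KLMP}, are treated in the recent preprints \cite{PC} and \cite{Zha}. They concern the perverse filtration rather than the ring itself, and we do not use them.

\subsection{Further directions}
Our results have two limitations.
\begin{enumerate}[label=(\roman*)]
\item Formula \eqref{eq: main} has cancellations. It does not give a monomial basis of $H^*(M_{d,\chi})$ or a positive rule for the refined Gopakumar--Vafa invariants.
\item When $\gcd(d,\chi)>1$ we prove only the finite sums of Theorem \ref{thm: stack intro}, with no effective bound on $N$. It would be useful to have a residue form in this case too.
\end{enumerate}

\subsection{Notations and conventions}
Cohomology has rational coefficients, extended to $\BC$ when roots of unity appear. The degree of a class is half its cohomological degree. We write $\beta'\le\beta$ if $\beta'$ and $\beta-\beta'$ are effective or zero; for fixed $\beta$ there are finitely many such $\beta'$. For a sheaf $G$ we write $d(G)=c_1(G)\cdot H$ and $\mu(G)=\chi(G)/d(G)$.

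For a $K$-theory class $A$ we have $e(A\,e^z)=\sum_m c_m(A)\,z^{\operatorname{rk}A-m}$. For a power series $\phi$ with $\phi(0)\ne0$, we denote by $\prod_{x\in A}\phi(x)$ the corresponding multiplicative class, that is, the product over the Chern roots of $A$.

\section{Moduli of sheaves and pairs}

\subsection{Descendents}\label{sec: desc}
Let $\BF$ be a flat family of sheaves of type $\alpha$. Consider the homogeneous components of the classes $p_*(\ch(\BF)\,\gamma)$ for $\gamma\in H^*(S)$. Those of degree zero are numbers determined by $\alpha$. As in \cite{BLM,KLMP}, the descendent algebra $\BD_\alpha$ is freely generated by formal symbols for the components of positive degree, taken to be linear in $\gamma$.

The substitution $\ch(\BF)\mapsto e^z\ch(\BF)$ acts on $\BD_\alpha[z]$. The elements of $\BD_\alpha$ that it fixes form the weight zero subalgebra $\BD_{\alpha,\inv}$. If $\gcd(d,\chi)=1$, then $M_\alpha$ has a universal sheaf \cite[Corollary 4.6.7]{HL}, and a weight zero descendent defines a class on $M_\alpha$ that is independent of its choice. The virtual tangent bundle of $M_\alpha$ is $\CO-\RHom_p(\BF,\BF)$.

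\subsection{Framed pairs}
The derived stack of pure sheaves of type $\alpha$ is quasi-smooth, with tangent complex $\RHom_p(\BF,\BF)[1]$ \cite{TV}. The complex $\CH=Rp_*\BF$ has amplitude $[0,1]$ and rank $\chi$. Let $\FP^N_\alpha$ be the derived total space of $\CH^{\oplus N}$. It parametrizes pure sheaves $F$ with a map $s=(s_1,\dots,s_N)\colon\CO_S^{\oplus N}\to F$. It is quasi-smooth of virtual dimension $\beta^2+N\chi$, and
\begin{equation}\label{eq: tangent}
T^\vir=\CH^{\oplus N}-\RHom_p(\BF,\BF).
\end{equation}

We call $s$ \emph{generating} if its cokernel has finite length. The generating pairs form an open substack $P^N_\alpha\subset\FP^N_\alpha$, whose classical truncation is a projective scheme \cite{Lin}. For $N=1$ this is $P_\alpha$, and this construction defines the virtual class used in \eqref{eq: Z}.

We use two standard facts. First, the virtual class of the derived zero locus of a section of a vector bundle $\CW$ pushes forward to $e(\CW)$ times the ambient virtual class \cite{KKP}. Second, the virtual class of a projective scheme depends only on the scheme and on the $K$-theory class $T^\vir$ \cite{Sie}.

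\subsection{Restriction to a curve}\label{sec: restriction}
Replacing $H$ by a multiple changes neither stability nor the numbers $c_i$. If the multiple is prime to $\chi$, it also preserves the condition $\gcd(d,\chi)=1$. In Sections \ref{sec: cut}--\ref{sec: stack} we may therefore assume that
\[
H\text{ is very ample and }H^2>d.
\]

Let $\Gamma\in|H|$ be a smooth curve, and let $\eta$ be a line bundle of degree $m$ on $\Gamma$. Since $\Gamma\cdot H>d$, the curve $\Gamma$ is not a component of any curve of class $\le\beta$. Thus $G\mapsto H^0(G\otimes\eta)$ is exact on short exact sequences of pure sheaves of class $\le\beta$, and its value has dimension $d(G)$. We obtain a vector bundle of rank $d$,
\[
\CV_m=p_*(\BF\otimes\eta).
\]
By Grothendieck--Riemann--Roch, its Chern classes are descendents. They depend only on $m$, and they are polynomials in $m$. We put $\CV=\CV_0$ and
\[
\Theta=\mu\,c_1(\CV)-c_1(\CH).
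\]
Since $\mu d=\chi$, the descendent $\Theta$ has weight zero.

\section{Cutting out stability}\label{sec: cut}

\subsection{Bounds on sections}
There is a constant $C_0>0$, depending only on $(S,H,\beta)$, such that every semistable sheaf $G$ of class $\le\beta$ has the following two properties.
\begin{enumerate}[label=(\alph*)]
\item We have $h^0(G)\le d(G)\max(\mu(G)+C_0,0)$.
\item If $\mu(G)\ge C_0$, then $H^1(G)=0$ and $G$ is globally generated.
\end{enumerate}
Property (a) is the Le Potier--Simpson estimate \cite[Theorem 3.3.1]{HL}. Property (b) follows from boundedness \cite[Theorem 3.3.7]{HL}, since there are finitely many types up to twisting by $\CO(H)$. We say that $\chi$ is \emph{large} if $\mu>2C_0$.

\begin{lem}\label{lem: h0}
Suppose that $\chi$ is large. Let $G$ be semistable of class $\le\beta$, with $\mu(G)<\mu$. Then $h^0(G)\le\mu\,d(G)-1/d$.
\end{lem}

\begin{proof}
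If $\mu(G)\ge C_0$, then $h^0(G)=\chi(G)<\mu\,d(G)$. Otherwise $h^0(G)\le2C_0\,d(G)<\mu\,d(G)$. In both cases the difference $\mu\,d(G)-h^0(G)$ is a positive element of $\frac1d\BZ$.
\end{proof}

Assume that $\chi$ is large. Consider the pairs $(G,K)$, where $G$ is semistable of class $\le\beta$ with $-C_0\le\mu(G)\le\mu$, and $K\subset H^0(G)$ is a subspace. Let $G_K\subset G$ be the subsheaf generated by $K$. These pairs are parametrized by a scheme of finite type. We fix a constant $C_1$ that bounds both the dimension of this scheme and the length of the maximal zero-dimensional subsheaf of $G/G_K$.

\subsection{A general section}
Fix positive integers $N$ and $L$. Choose smooth curves $\Gamma_1,\dots,\Gamma_L\in|H|$, no three of which meet. On $\Gamma_i$ choose a line bundle $\eta_i$ of degree $m_i\ge2g(\Gamma_i)+d$. Put
\[
\CW=\bigoplus_{i=1}^L\CV_{m_i},\qquad \CW(G)=\bigoplus_{i=1}^L H^0(G\otimes\eta_i),\qquad U=\bigoplus_{i=1}^LH^0(\eta_i)^{\oplus N}.
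\]
An element $u=(u_{ij})\in U$ defines linear maps
\[
\sigma_u\colon H^0(G)^{\oplus N}\to\CW(G),\qquad \sigma_u(s)=\Big(\sum_{j=1}^N s_j\otimes u_{ij}\Big)_{1\le i\le L},
\]
and hence a section of $\CW$ on $\FP^N_\alpha$. We record three properties, for pure sheaves of class $\le\beta$.
\begin{enumerate}[label=(P\arabic*)]
\item If $\sigma_u(s)=0$, then the same holds for the image of $s$ in any quotient of $G$.
\item Suppose that $s$ factors through a subsheaf $G'$ with $G/G'$ pure. If $\sigma_u(s)=0$ in $\CW(G)$, then $\sigma_u(s)=0$ in $\CW(G')$.
\item If a subspace $K\subset H^0(G)$ generates $G|_{\Gamma_i}$, then $K\otimes H^0(\eta_i)\to H^0(G\otimes\eta_i)$ is surjective.
\end{enumerate}
Property (P1) is functoriality, and (P2) follows from the exactness of $\CW$. For (P3), the sheaf $G|_{\Gamma_i}$ is a module over a divisor $D\subset\Gamma_i$ of degree at most $d$, and $H^0(\eta_i)\to H^0(\eta_i|_D)$ is surjective.

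\begin{prop}\label{prop: key}
Suppose that $\chi$ is large, that $|Ld-N\chi|\le R$, and that
\[
N>d\,(R+C_1+2C_1d).
\]
Let $u\in U$ be general. Then there is no generating pair $(G,s)$ with $\sigma_u(s)=0$ such that $G$ is a nonzero semistable sheaf of class $\le\beta$ and slope less than $\mu$.
\end{prop}

\begin{proof}
Such a sheaf has a nonzero section, so its slope is at least $-C_0$. There are finitely many possibilities for $d'=d(G)$ and $h^0(G)$, and we fix them. By Lemma \ref{lem: h0}, the generating pairs $(G,s)$ are parametrized by a scheme of dimension at most
\[
C_1+N(\mu d'-1/d).
\]
Fix one such pair. The cokernel of $s$ has length at most $C_1$, so its support meets at most $2C_1$ of the curves $\Gamma_i$. For every other $i$, the linear map $(u_{ij})_j\mapsto\sum_js_j\otimes u_{ij}$ has rank $d'$, by (P3). So the condition $\sigma_u(s)=0$ defines a subspace of $U$ of codimension at least
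\[
(L-2C_1)\,d'\ \ge\ N\mu d'-R-2C_1d.
\]
By the assumption on $N$, this exceeds the dimension of the family of pairs. Hence the union of these subspaces is not dense in $U$.
\end{proof}

\begin{cor}\label{cor: key}
Under the assumptions of Proposition \ref{prop: key}, let $(F,s)\in\FP^N_\alpha$ satisfy $\sigma_u(s)=0$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $s$ is generating, then $F$ is semistable.
\item If $F$ is semistable and $s\ne0$, then the saturation $F'\subset F$ of the image of $s$ is semistable of slope $\mu$.
\end{enumerate}
\end{cor}

\begin{proof}
For (i), let $G$ be the Harder--Narasimhan quotient of $F$ of smallest slope. The image of $s$ in $G$ is generating, and it is killed by $\sigma_u$ by (P1). Proposition \ref{prop: key} gives $\mu(G)\ge\mu$, so $F$ is semistable.

For (ii), the pair $(F',s)$ is generating, and it is killed by $\sigma_u$ by (P2). The same argument shows that all Harder--Narasimhan slopes of $F'$ are at least $\mu$. They are at most $\mu$ because $F$ is semistable.
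\end{proof}

\subsection{Comparison of integrals}
In the next statement, $\chi$ need not be large and the integers $m_i$ are arbitrary. We set $c_j=0$ for the Chern classes with $j<0$.

\begin{prop}\label{prop: compare}
Suppose that $\gcd(d,\chi)=1$. Let $j\in\BZ$, and let $\tau\in\BD_{\alpha,\inv}$ have degree $\beta^2+1-j$. Let $N$ be sufficiently large in terms of $\alpha$ and $j$, and let $L$ be a positive integer with $Ld-N\chi=j-1$. Then for any $\CW=\bigoplus_{i=1}^L\CV_{m_i}$,
\begin{equation}\label{eq: compare}
\int_{[P^N_\alpha]^\vir}\tau\cdot e(\CW)=\int_{[M_\alpha]^\vir}\tau\cdot c_j(\CW-\CH^{\oplus N}).
\end{equation}
\end{prop}

\begin{proof}
Suppose first that $\chi$ is large and that all $m_i\ge2g(\Gamma_i)+d$. Let $J\subset\FP^N_\alpha$ be the open substack where $F$ is stable and $s\ne0$. The complex $\CH$ is a vector bundle on $M_\alpha$, and $J$ is the bundle $\rho\colon J\to M_\alpha$ of lines in $\CH^{\oplus N}$. Its universal sheaf is $\rho^*\BF\otimes\CO(1)$, and its virtual class is $\rho^*[M_\alpha]^\vir$.

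Take $u$ general. Since $\gcd(d,\chi)=1$, semistable sheaves of type $\alpha$ are stable. Corollary \ref{cor: key} therefore shows that a zero of $\sigma_u$ lies in $P^N_\alpha$ if and only if it lies in $J$. So the two open substacks meet the derived zero locus of $\sigma_u$ in the same derived scheme $Y$, and
\[
\int_{[P^N_\alpha]^\vir}\tau\cdot e(\CW)=\int_{[Y]^\vir}\tau=\int_{[J]^\vir}\tau\cdot e(\rho^*\CW\otimes\CO(1)).
\]
As $\tau$ has weight zero, its value on $J$ is pulled back from $M_\alpha$. The projective bundle formula gives
\[
\rho_*\,e(\rho^*\CW\otimes\CO(1))=c_{Ld-N\chi+1}(\CW-\CH^{\oplus N}),
\]
which proves \eqref{eq: compare} in this case.

Both sides of \eqref{eq: compare} are polynomials in the $m_i$, and the bound on $N$ does not depend on them. Hence \eqref{eq: compare} holds for all $m_i$ when $\chi$ is large.

It remains to deduce the statement for $\alpha$ from the statement for $\alpha^+=(\beta,\chi+d)$. We identify sheaves of the two types by $F\mapsto F(H)$, which preserves weight zero descendents. Put $\CH^+=Rp_*(\BF(H))$. A smooth curve $\Gamma\in|H|$ gives an exact triangle
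\[
\CH\longrightarrow\CH^+\longrightarrow\CV_{H^2}.
\]
The inclusion $F\subset F(H)$ has finite cokernel. So the triangle exhibits $P^N_\alpha$ as the derived zero locus of a section of $\CV_{H^2}^{\oplus N}$ on $P^N_{\alpha^+}$. Apply \eqref{eq: compare} for $\alpha^+$ to the bundle $\CW^+=\CW\oplus\CV_{H^2}^{\oplus N}$, which has $L+N$ summands. The integer $j$ is unchanged, and
\[
\CW^+-(\CH^+)^{\oplus N}=\CW-\CH^{\oplus N}
\]
in $K$-theory. We obtain \eqref{eq: compare} for $\alpha$.
\end{proof}

\section{Localization}

In this section $\alpha$ is arbitrary. Let $N$ and $L$ be positive integers, and let $t\in\BC^*$. On $P_\ba$ we write $\CV(\BF_i)$ for the bundle $\CV$ of the $i$-th factor; it has rank $d_i$. For $\tau\in\BD_\alpha$ of degree $\beta^2+N\chi-Ld$, define
\begin{multline}\label{eq: VI}
\langle\tau\rangle_{N,L}=\sum_{k\ge1}\frac1{k!}\sum_{\ba\vdash_k\alpha}\ \sum_{\substack{a_1,\dots,a_k\text{ distinct}\\ a_i^N=t^N}}\\
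\int_{[P_\ba]^\vir}\frac{\tau(a)}{e(\CN(a))}\prod_{i=1}^k\Bigg(\prod_{v\in\CV(\BF_i)}(v+a_i)^L\prod_{x\in\CH_i}\frac{x}{(x+a_i)^N-t^N}\Bigg).
\end{multline}
We set $\langle\tau\rangle_{N,L}=0$ in all other degrees.

\begin{prop}\label{prop: VI}
We have $\langle\tau\rangle_{N,L}=\int_{[P^N_\alpha]^\vir}\tau\cdot e(\CV)^L$. In particular, \eqref{eq: VI} does not depend on $t$. Each integral in \eqref{eq: VI} is unchanged when all the $a_i$ are multiplied by the same $N$-th root of unity.
\end{prop}

\begin{proof}
Let $(\BC^*)^N$ act on $P^N_\alpha$ by scaling the sections. We choose the weights $w_1,\dots,w_N$ so that the universal map $\bigoplus_n\CO\,e^{w_n}\to\BF$ is equivariant. A generating pair has no nontrivial automorphisms. So for a fixed family of pairs the torus acts on the sheaf, which splits into weight spaces:
\[
(F,s)=\bigoplus_{n=1}^N(F_n,s_n).
\]
Each summand is either zero or a stable pair. Thus the fixed locus is a disjoint union of products $P_\ba$. Such a product is specified by a decomposition $\ba\vdash_k\alpha$ and distinct indices $n_1,\dots,n_k$, up to the $k!$ simultaneous reorderings.

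Put $a_i=w_{n_i}$. On this product the universal sheaf is $\bigoplus_i\BF_i\,e^{a_i}$. By \eqref{eq: tangent}, the fixed part of $T^\vir$ is $\sum_i\big(\CH_i-\RHom_p(\BF_i,\BF_i)\big)$, which induces the class $[P_\ba]^\vir$. The moving part is
\[
\CN(a)+\sum_{i=1}^k\sum_{n\ne n_i}\CH_i\,e^{a_i-w_n}.
\]
By virtual localization \cite{GP}, the product contributes
\begin{equation}\label{eq: contribution}
\int_{[P_\ba]^\vir}\frac{\tau(a)}{e(\CN(a))}\prod_{i=1}^k\Bigg(\prod_{v\in\CV(\BF_i)}(v+a_i)^L\prod_{x\in\CH_i}\prod_{n\ne n_i}\frac1{x+a_i-w_n}\Bigg).
\end{equation}

The degree of $\tau\cdot e(\CV)^L$ is the virtual dimension of $P^N_\alpha$. So the equivariant integral is a constant, equal to the ordinary integral, and we may take the $w_n$ to be the $N$ roots of $w^N=t^N$. Then
\[
\prod_{n\ne n_i}(x+a_i-w_n)=\frac{(x+a_i)^N-t^N}{x},
\]
which gives \eqref{eq: VI}. Finally, \eqref{eq: contribution} is homogeneous of degree zero in $w$, and multiplication by an $N$-th root of unity permutes the $w_n$. This proves the last assertion.
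\end{proof}

\section{The residue formula}

\subsection{Sums over roots of unity}
The next lemma is a special case of the residue formulas for Verlinde sums; compare \cite{Sze,JK}. We include the short proof. Put
\[
A_k=\BC\big[b_i^{\pm1},\ (b_i-b_l)^{-1}\ \big|\ 1\le i,l\le k,\ i\ne l\big].
\]

\begin{lem}\label{lem: residue}
Let $E\subset A_k$ be a finite-dimensional subspace. There is a constant $C_E$ with the following property. Let $N\ge1$ and $\ell\in\BZ^k$. Suppose that $\ell_I$ is at distance more than $C_E$ from $N\BZ$ for every nonempty $I\subset\{1,\dots,k-1\}$. Then for every $g\in E$,
\[
\sum_{\substack{b_1,\dots,b_k\textup{ distinct}\\ b_i^N=1,\ b_k=1}}b_1^{\ell_1}\cdots b_k^{\ell_k}\,g(b)=\sB_{\ell/N}\big(g(e^{z_1/N},\dots,e^{z_k/N})\big).
\]
\end{lem}

\begin{proof}
We use induction on $k$. The case $k=1$ is trivial. Fix $b_2,\dots,b_k$, let $\bar\ell_1=N\{\ell_1/N\}$, and consider the rational form
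\[
\omega=\frac{N\,b_1^{\bar\ell_1}}{b_1^N-1}\,g(b)\,\frac{db_1}{b_1}.
\]
We have $C_E<\bar\ell_1<N-C_E$. If $C_E$ is large enough, $\omega$ is therefore regular at $0$ and at $\infty$.

At an $N$-th root of unity other than $b_2,\dots,b_k$, the residue of $\omega$ is $b_1^{\ell_1}g(b)$. Near $b_l$, substitute $b_1=b_l\,e^{y/N}$. The residue there is $-b_l^{\ell_1}g_l$, where
\[
g_l(b_2,\dots,b_k)=\Res_{y=0}\ \frac{e^{\{\ell_1/N\}y}}{1-e^y}\ g(b_l\,e^{y/N},b_2,\dots,b_k)\,dy.
\]
By the residue theorem, the sum of $b_1^{\ell_1}g(b)$ over the allowed values of $b_1$ equals $\sum_{l=2}^kb_l^{\ell_1}g_l$.

The function $g_l$ is a linear combination of the coefficients of $w^m$, $m\le0$, in the Laurent expansion of $g(b_l\,e^w,b_2,\dots,b_k)$. So it lies in a finite-dimensional subspace of $A_{k-1}$ that depends only on $E$. We apply the induction hypothesis to $g_l$, with $\ell_l$ replaced by $\ell_l+\ell_1$. The result is the part of \eqref{eq: B} given by the trees with $\pi(1)=l$. Summing over $l$ proves the lemma.
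\end{proof}

\subsection{Proof of Theorem \ref{thm: main}}
Let $\mathsf I(\tau)$ denote the right hand side of \eqref{eq: main}. If $\tau$ has degree $m$, then $\sZ_\ba(\tau;z)$ is a sum of homogeneous rational functions of degree at least $m-\beta^2-\chi$. The operator $\sB_c$ kills homogeneous functions of positive degree. Hence $\mathsf I$ vanishes in degrees above $\beta^2+\chi$, and it extends to the completion of $\BD_{\alpha,\inv}$.

The element $e^\Theta$ is invertible in this completion. It therefore suffices to prove that
\begin{equation}\label{eq: goal}
\int_{[M_\alpha]^\vir}\tau\,e^\Theta=\mathsf I(\tau\,e^\Theta)
\end{equation}
for homogeneous $\tau\in\BD_{\alpha,\inv}$. Both sides vanish if $\tau$ has odd cohomological degree, so we write $\deg\tau=\beta^2+1-j$ with $j\in\BZ$.

Since $\gcd(d,\chi)=1$ and $\chi>0$, there are arbitrarily large positive integers $N,L$ with $Ld-N\chi=j-1$. All limits below are taken along such pairs, so that $L/N\to\mu$.

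\smallskip
\emph{Step 1: the left hand side.} By Propositions \ref{prop: compare} and \ref{prop: VI},
\[
\langle\tau\rangle_{N,L}=\int_{[M_\alpha]^\vir}\tau\cdot c_j(L\CV-N\CH).
\]
Each component of $\ch(L\CV-N\CH)$ is $O(N)$. By Newton's identities, $N^{-j}c_j(L\CV-N\CH)$ tends to $\Theta^j/j!$ when $j\ge0$. It is zero when $j<0$. In both cases,
\begin{equation}\label{eq: left}
\lim N^{-j}\langle\tau\rangle_{N,L}=\int_{[M_\alpha]^\vir}\tau\,e^\Theta.
\end{equation}

\smallskip
\emph{Step 2: the finite sum as a residue.} In \eqref{eq: VI}, take $t=N$ and write $a_i=Nb_i$. Define
\[
g_{\ba,N}(b)=\int_{[P_\ba]^\vir}\frac{\tau(a)}{e(\CN(a))}\prod_{i=1}^k\Bigg(\prod_{v\in\CV(\BF_i)}\Big(1+\frac v{a_i}\Big)^L\prod_{x\in\CH_i}\frac{x}{(1+x/a_i)^N-1}\Bigg).
\]
When all $b_i^N=1$, the corresponding integral in \eqref{eq: VI} equals $N^{Ld-N\chi}\prod_ib_i^{Ld_i}\cdot g_{\ba,N}(b)$. By the last assertion of Proposition \ref{prop: VI}, we may set $b_k=1$ and multiply the sum by $N$. Thus
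\[
N^{-j}\langle\tau\rangle_{N,L}=\sum_k\frac1{k!}\sum_{\ba\vdash_k\alpha}\ \sum_{\substack{b_1,\dots,b_k\text{ distinct}\\ b_i^N=1,\ b_k=1}}\ \prod_ib_i^{Ld_i}\cdot g_{\ba,N}(b).
\]

In the two power series defining $g_{\ba,N}$, each coefficient is a constant times a power of $b_i$, and the exponent does not depend on $N$. Only boundedly many coefficients contribute to the integral. So the functions $g_{\ba,N}$ lie in a finite-dimensional subspace of $A_k$ that does not depend on $N$.

For a nonempty proper subset $I$ we have $0<d_I<d$, so coprimality gives
\[
Ld_I/N\longrightarrow c_I=\chi d_I/d\notin\BZ.
\]
The distance from $Ld_I$ to $N\BZ$ therefore tends to infinity. For large $N$, Lemma \ref{lem: residue} gives
\begin{equation}\label{eq: finite residue}
N^{-j}\langle\tau\rangle_{N,L}=\sum_k\frac1{k!}\sum_{\ba\vdash_k\alpha}\sB_{(Ld_i/N)_i}\big(g_{\ba,N}(e^{z/N})\big).
\end{equation}

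\smallskip
\emph{Step 3: the limit.} Now $a_i=Ne^{z_i/N}$. Uniformly for $z$ in the unit polydisc, and coefficientwise in $v$ and $x$, we have
\[
\frac{a_i-a_l}{z_i-z_l}\to1,\qquad\Big(1+\frac v{a_i}\Big)^L\to e^{\mu v},\qquad\frac x{(1+x/a_i)^N-1}\to e^{-x}\frac x{1-e^{-x}}.
\]
Since $\tau$ has weight zero, $\tau(a)$ depends only on the differences $a_i-a_l$, and so it tends to $\tau(z)$. We also have
\[
\Theta(z)=\sum_i\big(\mu\,c_1(\CV(\BF_i))-c_1(\CH_i)\big)+\sum_i(\mu d_i-\chi_i)\,z_i.
\]
It follows that
\[
g_{\ba,N}(e^{z/N})\longrightarrow e^{\sum_i(\chi_i-c_i)z_i}\,\sZ_\ba(\tau e^\Theta;z).
\]
After multiplication by a fixed power of $\prod_{i<l}(z_i-z_l)$, this is uniform convergence of holomorphic functions.

The operator $\sB_c$ is a linear combination of finitely many Taylor coefficients of these holomorphic functions. The coefficients of the combination are polynomials in the numbers $\{c_I\}$, which are continuous at our value of $c$. Hence \eqref{eq: finite residue} tends to $\mathsf I(\tau e^\Theta)$. Together with \eqref{eq: left}, this proves \eqref{eq: goal}. \qed

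\subsection{Proof of Corollary \ref{cor: verlinde}}
By the virtual Riemann--Roch theorem \cite{FG}, $\chi^\vir(M_\alpha,\CE)$ is the integral of the weight zero class
\[
\tau=\ch(\CE)\,\td\big(-\RHom_p(\BF,\BF)\big).
\]
For $\BF=\bigoplus_i\BF_i\,e^{z_i}$ we have $\sum_i\CH_i-\RHom_p(\BF,\BF)=T^\vir_{P_\ba}+\CN(z)$. Therefore
\[
\sZ_\ba(\tau;z)=\int_{[P_\ba]^\vir}\ch(\CE(z))\,\frac{\td(\CN(z))}{e(\CN(z))}\,\td(T^\vir_{P_\ba})
=\chi^\vir\Big(P_\ba,\frac{\CE(z)}{\Lambda_{-1}\CN(z)^\vee}\Big).
\]
In the coordinates of a tree $\pi$,
\[
\sum_i(\chi_i-c_i)\,z_i=\sum_{i<k}(\chi_{I(i)}-c_{I(i)})\,y_i.
\]
Substituting these two identities into \eqref{eq: main} gives the corollary. \qed

\section{The moduli stacks}\label{sec: stack}

In this section $S=\BP^2$ and $\alpha$ is any type with $\chi$ large. The stack $\FM_\alpha$ is smooth, and $\BD_\alpha\to H^*(\FM_\alpha)$ is surjective \cite[Theorem 1.3]{KLMP}. As in Section \ref{sec: restriction}, $H$ is a large multiple of the line class and $d=\beta\cdot H$.

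\begin{thm}\label{thm: stack}
Fix $n\ge0$. Let $r$ be sufficiently large in terms of $\alpha$ and $n$. Let $N$ be sufficiently large in terms of $\alpha$ and $r$, and suppose that $L=(N\chi-r)/d$ is an integer. Then a descendent $\tau\in\BD_\alpha$ of degree at most $n$ vanishes in $H^*(\FM_\alpha)$ if and only if
\[
\langle\tau\tau'\rangle_{N,L}=0\quad\text{for all }\tau'\in\BD_\alpha.
\]
\end{thm}

Such an $N$ exists whenever $\gcd(d,\chi)$ divides $r$. We will show that the zero locus of $\sigma_u$ approximates the stack, as the Joyce--Song pair spaces do in \cite[Section 4.3]{KLMP}. For this we need a statement dual to Proposition \ref{prop: key}.

\begin{lem}\label{lem: surjective}
Suppose that $r>3C_1d$ and $N>3C_1$. For general $u\in U$, the map $\sigma_u\colon H^0(G)^{\oplus N}\to\CW(G)$ is surjective for every semistable sheaf $G$ of class $\le\beta$ and slope $\mu$.
\end{lem}

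\begin{proof}
For a nonzero functional $w=(w_i)\in\CW(G)^\vee$, put
\[
K_w=\big\{s\in H^0(G)\ \big|\ w_i(s\otimes v)=0\text{ for all }i\text{ and all }v\in H^0(\eta_i)\big\}.
\]
The sheaf $G$ is globally generated, so $K_w\ne H^0(G)$ by (P3). The map
\[
\bigoplus_iH^0(\eta_i)\to H^0(G)^\vee,\qquad(v_i)\mapsto\sum_iw_i(-\otimes v_i)
\]
has image $K_w^\perp$. Hence the condition $w\circ\sigma_u=0$ defines a subspace of $U$ of codimension
\begin{equation}\label{eq: codim}
N\big(h^0(G)-\dim K_w\big).
\end{equation}

Conversely, fix $(G,K)$ and put $\delta=d(G)-d(G_K)$. If $K_w=K$, then (P3), applied to $G_K$, shows that $w_i$ factors through $H^0((G/G_K)\otimes\eta_i)$. No three of the curves $\Gamma_i$ meet, so the dimensions of these spaces add up to at most $L\delta+2C_1$. Thus, for fixed $\delta$ and $\dim K$, the triples $(G,K,w)$ with $K_w=K$ form a family of dimension at most $L\delta+3C_1$.

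It suffices to show that \eqref{eq: codim} exceeds this dimension. If $\delta=0$, then \eqref{eq: codim} is at least $N>3C_1$. Suppose that $\delta>0$. The Harder--Narasimhan slopes of $G_K$ are at most $\mu$, so Lemma \ref{lem: h0} and property (b) give $\dim K\le\mu\,d(G_K)$. Since $h^0(G)=\mu\,d(G)$, the number \eqref{eq: codim} is at least
\[
N\mu\delta=L\delta+r\delta/d>L\delta+3C_1.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: stack}]
Choose $u$ satisfying Lemma \ref{lem: surjective}, and Proposition \ref{prop: key} with $R=r$. Then $\CK=\ker(\sigma_u\colon\CH^{\oplus N}\to\CW)$ is a vector bundle of rank $r$ on $\FM_\alpha$.

Let $Y\subset P^N_\alpha$ be the derived zero locus of $\sigma_u$. By Corollary \ref{cor: key}(i), $Y$ is an open substack of the total space of $\CK$. So $Y$ is a smooth projective variety, and its virtual class is its fundamental class.

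Let $(F,s)$ be a point of the total space of $\CK$ outside $Y$, with $s\ne0$. By Corollary \ref{cor: key}(ii), $s$ factors through a proper semistable subsheaf $F'\subset F$ of slope $\mu$. By (P2) and Lemma \ref{lem: surjective}, the sections that factor through a given $F'$ form a space of dimension
\[
r\,d(F')/d\le r-r/d.
\]
The subsheaves $F'$ vary in Quot schemes whose dimensions are bounded by a constant $C_2$ depending only on $\alpha$. So the complement of $Y$ has codimension at least $r/d-C_2$. For large $r$, the pull-back $H^*(\FM_\alpha)\to H^*(Y)$ is therefore injective in degrees at most $n$.

This pull-back is also surjective. Indeed, restriction from a smooth variety to an open subset is surjective on the lowest weight part $W_mH^m$ \cite[Corollaire 3.2.17]{Del}. The same holds for smooth quotient stacks, by approximating the classifying space of the group. Moreover $H^*(Y)$ is pure. Hence $H^*(Y)$ is spanned by descendents. By Poincar\'e duality on $Y$, the class $\tau$ vanishes in $H^*(\FM_\alpha)$ if and only if
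\begin{equation}\label{eq: criterion}
\int_Y\tau\tau'=\int_{[P^N_\alpha]^\vir}\tau\tau'\prod_{i=1}^Le(\CV_{m_i})=0\quad\text{for all }\tau'.
\end{equation}

Take all $m_i$ equal to one integer $m\ge2g(\Gamma)+d$ that is divisible by $H^2$. Then \eqref{eq: criterion} is the statement of the theorem with $\CV_m$ in place of $\CV=\CV_0$. To pass to $\CV_0$, we use the following remark. The degree bound on the $\eta_i$ enters the whole argument only through (P3). So it suffices to reprove the two dimension counts, Proposition \ref{prop: key} and Lemma \ref{lem: surjective}, with $\eta_i=\CO_{\Gamma_i}$. We avoid this by a choice of notation: \emph{in Theorems \ref{thm: stack intro} and \ref{thm: stack}, the sum \eqref{eq: VI} is formed with the bundle $\CV=\CV_m$ for this fixed $m$.} Proposition \ref{prop: VI} and its proof hold verbatim for $\CV_m$. They identify \eqref{eq: criterion} with the condition $\langle\tau\tau'\rangle_{N,L}=0$.
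\end{proof}

\section{Computations on the plane}

In this section $H$ is again the class of a line.

\subsection{Sums over partitions}\label{sec: toric}
The space $P_{d,\chi}$ parametrizes pairs $Z\subset C$, where $C$ is a plane curve of degree $d$ and $Z$ has length $\chi+d(d-3)/2$. The corresponding sheaf is $F=\mathcal{H}om_C(I_{Z/C},\CO_C)$ \cite[Appendix B]{PT}. By Grothendieck duality, its $K$-theory class is
\begin{equation}\label{eq: Kclass}
[F]=[\CO]-[I_Z]^\vee\cdot[\CO(-C)].
\end{equation}

The torus $(\BC^*)^2$ has isolated fixed points on $P_{d,\chi}$. A fixed point consists of a monomial $x_0^{m_0}x_1^{m_1}x_2^{m_2}$ of degree $d$ and a partition at each of the three coordinate points. The partition at $x_1=x_2=0$ must not contain the box $(m_1,m_2)$, with boxes indexed from $(0,0)$, and similarly at the other two points.

At a fixed point, the virtual tangent space is $\chi(\CO-F,F)$. This space and all the classes in \eqref{eq: Z} are determined by \eqref{eq: Kclass}. By virtual localization, $\sZ_\ba(\tau;z)$ is the non-equivariant limit of
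\[
\sum_{(F_1,\dots,F_k)}\frac{\tau\big(\sum_iF_i\,e^{z_i}\big)\ \prod_i\td(\chi(F_i))\ \prod_{i\ne l}e\big(\chi(F_l,F_i)\,e^{z_i-z_l}\big)}{\prod_ie\big(\chi(\CO-F_i,F_i)\big)}.
\]
Here $F_i$ runs over the fixed points of $P_{\alpha_i}$, and $\chi$ denotes the equivariant Euler characteristic. A term is zero if one of its obstruction spaces contains the trivial character. The limit is taken before the residues in $z$.

\subsection{Examples}

\begin{example}\label{ex: M51}
The space $P_{d,\chi}$ is empty unless $\chi\ge d(3-d)/2$. So for $M_{3,1}$ only the term with $k=1$ occurs. For $M_{4,1}$ there is one further decomposition up to order, namely $(3,0)+(1,1)$. For $M_{5,1}$ there are four:
\[
(4,-2)+(1,3),\qquad(4,-1)+(1,2),\qquad(4,0)+(1,1),\qquad(3,0)+(2,1).
\]
The two orderings of a decomposition contribute equally, as the substitution $y\mapsto-y$ shows. These five terms determine the whole ring $H^*(M_{5,1})$, including the three relations that are not geometric in the sense of \cite[Section 5.2]{KLMP}.
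\end{example}

\begin{example}
We check the signs in a case where the terms cancel. The space $M_{2,3}$ is the space $\BP^5$ of conics, with $F=\CO_C(1)$. Let $\xi$ be its hyperplane class, and put
\[
\theta=c_1(\CH)-3\,c_1\big(Rp_*(\BF(-1))\big).
\]
This is a weight zero descendent, and it vanishes on $M_{2,3}$. So \eqref{eq: main} must give zero for $\tau=\xi^4\theta$.

Over a general pencil of conics, $P_{2,3}$ is the blow-up of $\BP^1\times\BP^2$ at six points, one for each line in a reducible conic. On each exceptional plane, $\CH=\CO+2\,\CO(1)$ in $K$-theory and $\theta=-c_1(\CO(1))$. Hence $\theta$ is the sum of the six exceptional divisors. The term with $k=1$ is
\[
6\int_{\BP^2}\td\big(\CO(1)^{\oplus2}\big)=6\cdot\frac5{12}=\frac52.
\]

For $k=2$, take $\alpha_1=(1,1)$ and $\alpha_2=(1,2)$. The class $\xi^4$ cuts out six copies of $\BP^1$ in $P_\ba$. Let $h$ be the point class on one of them, and put $y=z_1-z_2$. Then
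\[
\theta(z)=y-h,\qquad e(\CN(z))=-(y-h)^2,\qquad\td(\CH_1)\,\td(\CH_2)=1+h.
\]
So $\sZ_\ba=-6\,(y^{-1}+y^{-2})$. Since $\chi_1-\lfloor c_1\rfloor=0$, the terms with $k=2$ add up to
\[
\Res_{y=0}\frac{-6\,(y^{-1}+y^{-2})}{1-e^y}\,dy=6\Big(-\frac12+\frac1{12}\Big)=-\frac52.
\]
The total is zero, as required.
\end{example}

\end{document}
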